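\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\F}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\cross}{cr}
\DeclareMathOperator*{\colim}{colim}

\numberwithin{equation}{section}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{coralph}[theoremalph]{Corollary}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{mydef}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}
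\title{Finiteness and detection of $\Sq^0$-families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that each line of the $E_2$-page of the $2$-primary Adams spectral sequence contains only finitely many $\Sq^0$-families of indecomposables. Explicit calculation had established this through the $5$-line. We regard the Steenrod algebra as one value of a functor, and show that its cohomology splits as a tensor product along the long gaps in the binary expansion of the internal degree. We then lift this splitting to spectra and use a $v_1$-periodic class to detect products. As a result, Mahowald's elements $\eta_j$ have nonzero products of every length.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $\Ext^{s,t}=\Ext^{s,t}_{\mathcal A}(\F_2,\F_2)$ be the $E_2$-page of the Adams spectral sequence (ASS) for the $2$-complete sphere. Squaring in the dual Steenrod algebra induces a ring endomorphism
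\[\Sq^0\colon \Ext^{s,t}\to\Ext^{s,2t}.\]
The \emph{$\Sq^0$-family} of a class $x$ is the sequence $x,\Sq^0x,\Sq^0\Sq^0x,\ldots$. The Hopf classes $h_j$ and the Kervaire classes $h_j^2$ are the first examples. Our main theorem says that finitely many such families account for everything new on any given line.

\begin{theoremalph}\label{thm:finite}
For every $s\geq1$, the vector space $\Ext^{s,\ast}$ is spanned by decomposable classes together with finitely many $\Sq^0$-families. It suffices to take the families of classes with $t<2^{3s(4s+5)}$.
\end{theoremalph}

The structure behind this theorem also lets us detect elements of $\pi_\ast\Sph$. For $j\geq3$, write $\eta_j\in\pi_{2^j}\Sph$ for any element detected by $h_1h_j$. Such elements exist by a theorem of Mahowald \cite{mahowald}.

\begin{theoremalph}\label{thm:products}
For every $m\geq1$ there are integers $e$ and $s$ with the following property. If $j_1\geq e$ and $j_{k+1}-j_k\geq e$ for $1\leq k<m$, then
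\[\eta_{j_1}\eta_{j_2}\cdots\eta_{j_m}\neq0\]
and this product has Adams filtration less than $s$. In particular, the ideal of elements of positive degree in $\pi_\ast\Sph$ is not nilpotent.
\end{theoremalph}

Each element of this ideal is nilpotent, by Nishida's theorem \cite{nishida}. Since $h_1^4=0$, the products in Th.\ref{thm:products} are invisible to the multiplication on the $E_2$-page once $m\geq4$.

\subsection{History and motivation}

The best understood infinite families in the ASS are the $v_1$-periodic ones, which climb along the vanishing line. Adams detected them with $K$-theory \cite{adamsj}. Carrick--Davies \cite{cd} recently gave a short account of this by mapping the sphere to a small object whose spectral sequence can be written down without calculating any Ext groups.

The $\Sq^0$-families run along the bottom of the chart instead. They carry the Hopf and Kervaire invariant problems, and Minami's \emph{New Doomsday Conjecture} \cite{minami} predicts that in each of them only finitely many classes survive. Our knowledge of these families has come one line at a time. Adams determined the lines $s\leq2$ \cite{adamshopf}, Wang the $3$-line \cite{wang}, Lin the $4$-line \cite{lin}, and Lin and Chen the $5$-line \cite{lin,chen}. On each line the indecomposables turned out to form a finite list of families:
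\[h;\qquad c;\qquad d,e,f,g,p,D_3,p';\qquad\ldots\]
We know of no earlier argument that this persists for all $s$.

The May spectral sequence does not give one. On its $E_1$-page the generator $h_{i,j}$ has degree $2^j(2^i-1)$, so already the first line contains infinitely many families, one for each length $i$ of a string of binary ones. The problem is to show that long strings always cancel.

\subsection{Functorial techniques}

Write $\alpha(t)$ for the number of ones in the binary expansion of $t\geq0$. We deduce Th.\ref{thm:finite} from the following description of the $s$-line.

\begin{theoremalph}\label{thm:structure}
Let $s\geq1$ and $d=4s+4$.
\begin{enumerate}
\item If $\alpha(t)\geq3s$, then $\Ext^{i,t}=0$ for all $i\leq s$.
\item If $0\leq a<2^{j-d}$ and $b\geq0$ is divisible by $2^j$, then multiplication is an isomorphism
\[\bigoplus_{i+i'=s}\Ext^{i,a}\otimes\Ext^{i',b}\xrightarrow{\ \simeq\ }\Ext^{s,a+b}.\]
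\item If $2^d$ divides $t$, then $\Sq^0\colon\Ext^{s,t}\to\Ext^{s,2t}$ is an isomorphism.
\end{enumerate}
\end{theoremalph}

Thus a calculation in a finite range of stems determines the whole $s$-line. Part 2 of the next statement confirms a conjecture of H\u{u}ng \cite{hung} that $\Sq^0$ is eventually an isomorphism on Ext.

\begin{coralph}\label{cor:bounded}
Fix $s\geq1$.
\begin{enumerate}
\item The dimension of $\Ext^{s,t}$ is bounded independently of $t$. Hence so is the order of $\pi_k\Sph$ modulo Adams filtration $s+1$, independently of $k$.
\item On $\Ext^{s,\ast}$, the kernel of $(\Sq^0)^i$ is the same for all $i\geq4s+4$.
\end{enumerate}
\end{coralph}

The dual Steenrod algebra represents the group of units with constant term $1$ in a twisted power series ring on one letter. We replace the letter by a vector space of letters. The bar complex then becomes a complex of polynomial functors, whose connectivity can be read from its derivatives. In a derivative each letter occurs once, and the differential only glues letters into words. Each letter sits at a binary digit, and the gluings at different digits are independent. Every occupied digit therefore forces homology upwards by a definite amount, and this bounds the number of digits visible in filtration $s$.

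For Th.\ref{thm:products}, we let $j$ tend to infinity. By Th.\ref{thm:structure}, the part of the sphere near stem $2^j$ in bounded filtration then behaves like a spectrum with one cell for each basis element of $\Ext^{\ast,2^j}$. The cells $h_j$ and $h_{j-1}^2$ form a mod $2$ Moore spectrum, on which $\eta_j$ becomes the class $\widetilde v_1$. Widely separated values of $j$ give smash products of these spectra, and no smash power of $\widetilde v_1$ vanishes.

\subsection*{Outline}
\begin{itemize}
\item In \S\ref{sec:functor}, we extend the bar complex of the Steenrod algebra to a functor and define its derivatives.
\item In \S\ref{sec:derivatives}, we express the derivatives through a Lie algebra of words and estimate their connectivity.
\item In \S\ref{sec:lines}, we prove Ths.\ref{thm:finite} and \ref{thm:structure} and Cor.\ref{cor:bounded}.
\item In \S\ref{sec:spectra}, we attach filtered spectra to sequences of highly divisible degrees and prove a K\"unneth theorem for them.
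\item In \S\ref{sec:detection}, we prove Th.\ref{thm:products}.
\end{itemize}
The reader interested only in Ext may stop after \S\ref{sec:lines}.

\subsection*{Other work}
Cross effects are due to Eilenberg--Mac Lane \cite{em} and their stabilisation to Dold--Puppe \cite{dp}. Testing a functor on its derivatives is the basic idea of Goodwillie calculus \cite{goodwillie}. The complexes of \S\ref{ssec:connectivity} are chessboard complexes with coefficients. For the connectivity of ordinary chessboard complexes see \cite{blvz}, and for their relation to Lie algebra homology see \cite{wachs}. We need only a very weak estimate, which we prove directly. Ultraproducts were brought into chromatic homotopy theory by Barthel--Schlank--Stapleton \cite{bss}, who vary the prime rather than the stem.

Uniform patterns of differentials on $\Sq^0$-families are studied by Burklund--Xu \cite{bx}. Long nonzero products were known with the prime allowed to grow, for example powers of $\beta_1$ \cite{lr}.

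\subsection*{Future work}
We treat only the prime $2$. The constants in Ths.\ref{thm:finite} and \ref{thm:structure} are not optimal, and our proof of Th.\ref{thm:products} gives no explicit $e$ or $s$. We do not prove the New Doomsday Conjecture, although the towers of \S\ref{sec:spectra} seem a natural setting for it.

\subsection{Notation}
We write $\F=\F_2$ and $H=\mathrm H\F$. Vector spaces, algebras and homology are over $\F$, so there are no signs. The functors $\Sym^d$, $\Lambda^d$ and $\Gamma^d$ are the symmetric, exterior and divided powers. The \emph{Verschiebung} $V\colon\Gamma^{2d}\to\Gamma^d$ is the dual of squaring. We write $K(l)$ for the simplicial vector space whose normalised complex is $\F$ in degree $l$. The sphere $\Sph$ is $2$-complete.

\subsection{Basic assumptions}\label{ssec:assumptions}
Besides Milnor's description of $\mathcal A_\ast$, the Poincar\'e--Birkhoff--Witt theorem and the Chevalley--Eilenberg complex, we use the following facts.
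\begin{itemize}
\item Let $T$ be a functor of vector spaces with $T(0)=0$. Then $\pi_{l+e}T(K(l))$ vanishes for $e<0$ and is independent of $l$ for $e<l$. We call this group $T^{\mathrm{st}}_e$. Short exact sequences of such functors give long exact sequences, and $(T\otimes T')^{\mathrm{st}}_\ast=0$ for two such functors \cite{dp}.
\item There are isomorphisms $\pi_{i+d}\Lambda^d(K(l+1))\simeq\pi_i\Gamma^d(K(l))$; see \cite[I.4.3.2.1]{illusie}.
\item The Adams tower of $\Sph$ has a pairing which induces the product on Ext. We have $\Ext^{1,2^j}=\F\{h_j\}$ and $h_{j-1}^2\neq0$, and $d_2(h_j)=h_0h_{j-1}^2$ for $j\geq4$; see \cite[\S2.3, \S3.4]{green}.
\item The group $\pi_2\Sph/2$ is cyclic of order $4$. Its generators $\pm\widetilde v_1$ are the elements which project to $\eta$ on the top cell, and they are nonzero in $K(1)$-homology, as they are nonzero in $\pi_2\mathrm{KU}/2$; see \cite{adamsj} or \cite[\S6]{cd}. Here, and in the proof of Th.\ref{thm:products}, $K(1)$ is Morava $K$-theory.
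\end{itemize}

\section{The Steenrod algebra as a functor}\label{sec:functor}

In this section we construct the functors to which the rest of the argument applies, and give a criterion for their connectivity.

\subsection{Construction of the functor}

Let $L$ be a finite-dimensional vector space and $R$ a commutative algebra. Give $\prod_{i\geq0}R\otimes L^{\otimes i}$ the associative multiplication
\[(a\otimes w)(a'\otimes w')=a\,(a')^{2^i}\otimes ww',\qquad w\in L^{\otimes i}.\]
The elements with constant term $1$ form a group. As $R$ varies, we obtain an affine group scheme $G(L)$ with coordinate ring $\Sym\big(\bigoplus_{i\geq1}(L^{\otimes i})^\vee\big)$. This is a graded Hopf algebra when $(L^{\otimes i})^\vee$ is placed in \emph{internal degree} $2^i-1$. For $L=\F$ it is
\[\F[\zeta_1,\zeta_2,\ldots],\qquad \Delta\zeta_n=\sum_i\zeta_i\otimes\zeta_{n-i}^{2^i},\]
which is the dual Steenrod algebra.

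\begin{mydef}
Let $\D(L)$ be the graded dual of the coordinate ring of $G(L)$. Let $C_t(L)$ be the part of internal degree $t$ in the normalised bar complex of the augmented algebra $\D(L)$.
\end{mydef}

As a coalgebra, $\D(L)=\bigotimes_{i\geq1}\Gamma(L^{\otimes i})$, naturally in $L$. The vector space $H_sC_t(\F)$ is dual to $\Ext^{s,t}$. There are natural chain maps
\[\Delta\colon C_{a+b}\to C_a\otimes C_b,\qquad V\colon C_{2t}\to C_t.\]
The first is deconcatenation. The second is induced by the Frobenius endomorphism of $G(L)$, which acts on each factor $\Gamma(L^{\otimes i})$ by the Verschiebung. At $L=\F$ these maps are dual to the product and to $\Sq^0$.

\subsection{Derivatives}

Let $F$ be a functor from finite-dimensional vector spaces to vector spaces or chain complexes. Killing the summand $L_i$ induces an idempotent $e_i$ of $F(L_1\oplus\cdots\oplus L_r)$, and these idempotents commute. An element has \emph{support} $I\subseteq\{1,\ldots,r\}$ if it is killed by $e_i$ for $i\in I$ and fixed by $e_i$ for $i\notin I$. The summand of full support is the cross effect $\cross_rF(L_1,\ldots,L_r)$.

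We call $F$ \emph{polynomial} if $\cross_rF=0$ for all large $r$. If $F\neq0$, the last nonzero cross effect is additive in each variable. Polynomial functors are closed under subquotients and tensor products. Each $C_t$ is a finite complex of polynomial functors.

\begin{mydef}
Let $F$ be a functor to chain complexes in nonnegative degrees. For $r\geq0$ and $l\geq1$, let $\partial_{r,l}F$ be the total complex of the simplicial chain complex $\cross_rF(K(l),\ldots,K(l))$, shifted down by $rl$.
\end{mydef}

\begin{lemma}\label{lem:criterion}
Suppose each $H_jF$ is polynomial. Suppose also that for every $r\geq0$ there is an $l$ such that $H_j\partial_{r,l}F=0$ for $j\leq s$. Then $H_jF=0$ for $j\leq s$.
\end{lemma}

\begin{proof}
Otherwise, let $j\leq s$ be least with $H_jF\neq0$, and let $\cross_rH_jF$ be its last nonzero cross effect. By additivity this has the form $\Psi\otimes L_1\otimes\cdots\otimes L_r$ with $\Psi\neq0$. Consider the spectral sequence
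\[\pi_a\cross_rH_bF(K(l),\ldots,K(l))\implies H_{a+b-rl}\,\partial_{r,l}F.\]
The left side vanishes for $b<j$. It also vanishes for $a<rl$ by the Eilenberg--Zilber theorem, since it is the homotopy of the diagonal of an $r$-fold simplicial object which is zero unless all $r$ indices are at least $l$. Hence
\[H_j\partial_{r,l}F\simeq\pi_{rl}(\Psi\otimes K(l)^{\otimes r})=\Psi\]
for every $l$, a contradiction.
\end{proof}

\section{The derivatives of the bar complex}\label{sec:derivatives}

We now compute $\partial_{r,l}C_t$, up to a spectral sequence, in terms of words in the letters $1,\ldots,r$. The coefficients of these words come from divided powers.

\subsection{Stable divided powers}

For $v\geq0$, put $\B_v=(\Gamma^{2^v})^{\mathrm{st}}_\ast$. The natural pairings
\begin{equation}\label{eq:pairing}
\Gamma^d(U)\otimes\Gamma^d(U')\to\Gamma^d(U\otimes U')
\end{equation}
are associative, commutative and unital, and they commute with the Verschiebung. So $\B_v$ is a commutative algebra in nonnegative degrees, and $V\colon\B_{v+1}\to\B_v$ is a map of algebras.

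\begin{lemma}\label{lem:divided}
If $d\geq1$ is not a power of $2$, then $(\Gamma^d)^{\mathrm{st}}_\ast=0$. The map $V\colon\B_{v+1}\to\B_v$ is an isomorphism in degrees less than $2^{v+1}-1$.
\end{lemma}

\begin{proof}
In the first case some $\binom da$ with $0<a<d$ is odd, so $\Gamma^d$ is a retract of $\Gamma^a\otimes\Gamma^{d-a}$.

For the second claim, put $d=2^v$. Filter $\Sym^\ast$ by the powers of the ideal generated by squares. In degree $2d$ the quotients are $\Sym^i\otimes\Lambda^{2d-2i}$ for $0\leq i\leq d$, and the case $i=d$ is the image of squaring. Dually, $V\colon\Gamma^{2d}\to\Gamma^d$ is surjective, and its kernel has a filtration with quotients $\Lambda^{2d}$ and $\Gamma^i\otimes\Lambda^{2d-2i}$ for $0<i<d$. The latter are stably trivial. By the second fact in \S\ref{ssec:assumptions}, $(\Lambda^{2d})^{\mathrm{st}}_e=0$ for $e<2d-1$.
\end{proof}

\subsection{A Lie algebra of words}

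Fix $r\geq0$. Let
\[\g=\bigoplus_{w}\bigoplus_{v\geq0}\B_v\,w,\]
where $w$ runs over the nonempty words in $1,\ldots,r$ with no repeated letter. For $\xi\in\B_v$ and $\xi'\in\B_{v'}$, define
\[\xi w\circ\xi'w'=\big(\xi\cdot V^{|w|}\xi'\big)\,ww'\in\B_v\,ww'\]
if $v'=v+|w|$ and the words have no letter in common. Otherwise let the product be zero. This product is associative, and we give $\g$ the commutator bracket.

In the summand $\B_vw$, we assign to the letters of $w$ the \emph{types} $v,v+1,\ldots,v+|w|-1$, in order. A nonzero product does not change the type of any letter.

\begin{mydef}
A \emph{typing} is a function $\tau$ from a set of letters to the nonnegative integers. Its \emph{weight} is $|\tau|=\sum_i2^{\tau(i)}$. Let $M(\tau)$ be the summand of the Chevalley--Eilenberg complex $\Lambda^\ast\g$ spanned by those products
\[\xi_1w_1\wedge\cdots\wedge\xi_qw_q\]
which use each letter $i$ in the domain of $\tau$ exactly once, with type $\tau(i)$, and no other letter. This element has degree $q+\sum_k|\xi_k|$.
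\end{mydef}

\begin{prop}\label{prop:ss}
There are spectral sequences converging to the homology of $\partial_{r,l}C_t$ and of $\partial_{r,l}(C_a\otimes C_b)$. In total degrees less than $l-1$, their $E^2$-pages are
\[\bigoplus_{|\tau|=t}H_\ast M(\tau)\qquad\text{and}\qquad\bigoplus_{(\tau,I)}H_\ast M(\tau|_I)\otimes H_\ast M(\tau|_{I^c}).\]
Here $\tau$ runs over typings of $\{1,\ldots,r\}$, and $I$ over subsets with $\tau|_I$ of weight $a$ and $\tau|_{I^c}$ of weight $b$.

On these pages, $\Delta$ is induced by the usual coproduct of $\Lambda^\ast\g$. The map $V$ is zero on $H_\ast M(\tau)$ if some letter has type $0$. Otherwise it is induced by the map $M(\tau)\to M(\tau-1)$ which applies $V$ to every coefficient.
\end{prop}

\begin{proof}
Let $\mathcal H=\pi_\ast\D(K(l)^{\oplus r})$, a Hopf algebra. Filter by the bar degree. The $E^1$-page is then the part of full support, in the given internal degree, of the bar complex of $\mathcal H$ or of its tensor square. The maps $\Delta$ and $V$ respect this filtration. We identify the relevant part of $\mathcal H$ in two steps.

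\emph{The additive structure.} As a simplicial coalgebra,
\[\D(K(l)^{\oplus r})=\bigotimes_w\Gamma(K_w).\]
Here $w$ runs over all nonempty words, and $K_w=K(l)^{\otimes|w|}$ is homotopy equivalent to $K(|w|l)$. A class in $\pi_\ast\Gamma^d(K_w)$ with $d\geq1$ has degree at least $|w|l$, and its support is the set of letters in $w$.

Define the \emph{excess} of a class with support $I$ to be its degree minus $|I|l$. Excess is nonnegative. The support of a product, or of a tensor, is the union of the supports of its factors. So its excess is the sum of their excesses if the supports are disjoint, and is at least $l$ otherwise. In particular the classes of excess at least $l$ span an ideal of $\mathcal H$. After the shift by $rl$, the total degree on the $E^1$-page is the excess plus the bar degree. We may therefore work modulo this ideal, and with tensors of classes having disjoint supports.

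In excess less than $l$, only words without repeated letters contribute, and they contribute in the stable range. By Lm.\ref{lem:divided}, the factor $\Gamma(K_w)$ gives the unit and $\bigoplus_v\B_vw$, with $\B_vw$ coming from $\Gamma^{2^v}(K_w)$. These classes are primitive for degree reasons. The internal degree of $\B_vw$ is $2^v(2^{|w|}-1)$, which is the weight of its letters. Thus, in this range, $\mathcal H$ is the sum of the tensor products of such spaces over sets of pairwise disjoint words.

\emph{The product.} Let $w$ and $w'$ be disjoint, with $|w|=i$. Restricted to the coordinates $K_w$ and $K_{w'}$, the group law is
\[(1+x)(1+y)=1+x+y+x\otimes y^{(2^i)},\]
where $y^{(2^i)}$ is the $i$-fold Frobenius of $y$ and the last term lies in the coordinate $K_{ww'}$. That term induces a map $\Gamma(K_w)\otimes\Gamma(K_{w'})\to\Gamma(K_{ww'})$. On $\Gamma^d\otimes\Gamma^{d'}$ this map is zero unless $d'=2^id$, and then it is $1\otimes V^i$ followed by (\ref{eq:pairing}). On our classes it is therefore the product $\circ$. Since $\xi w$ and $\xi'w'$ are primitive, their product in $\mathcal H$ is
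\[\xi w\cdot\xi'w'=\xi w\otimes\xi'w'+\xi w\circ\xi'w'.\]
The first term lies in the homotopy of $\Gamma(K_w)\otimes\Gamma(K_{w'})$, and is the same for either order of multiplication. Hence commutators in $\mathcal H$ agree with the bracket of $\g$.

The same calculation shows that a product of $q$ classes on disjoint words equals their tensor product, plus terms with fewer than $q$ tensor factors. By the Poincar\'e--Birkhoff--Witt theorem, in excess less than $l$ the Hopf algebra $\mathcal H$ agrees with the part of the enveloping algebra $U(\g)$ in which no letter is repeated.

Finally, the antisymmetrisation map from $\Lambda^\ast\g$ to the bar complex of $U(\g)$ is a quasi-isomorphism of coalgebras. It is natural in $\g$, and it respects the multiplicities and types of the letters. This identifies both $E^2$-pages and the map $\Delta$. The description of $V$ holds because $V$ acts on each $\Gamma(K_w)$ by the Verschiebung, which is zero on $\Gamma^1$.
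\end{proof}

\subsection{Connectivity}\label{ssec:connectivity}

For a typing $\tau$, let $\nu_v$ be the number of letters of type $v$, and put $\nu_{-1}=0$.

\begin{mydef}
The \emph{cost} of $\tau$ is $c(\tau)=\sum_{v\geq0}c_v$, where
\[c_v=\begin{cases}\nu_v-\nu_{v-1}&\text{if }\nu_v>\nu_{v-1},\\ 1&\text{if }\nu_v=\nu_{v-1}>0,\\ 0&\text{otherwise.}\end{cases}\]
\end{mydef}

\begin{prop}\label{prop:connectivity}
We have $H_iM(\tau)=0$ for $i<c(\tau)$.
\end{prop}

\begin{proof}
Call $(i,i')$ a \emph{link at $v$} if $\tau(i)=v-1$ and $\tau(i')=v$. A \emph{matching} is a set of links in which each letter occurs at most once as a first entry and at most once as a second entry. Matchings correspond to the partitions of the letters into words of consecutive types. The number of words is the number of letters which are not second entries. The differential of $M(\tau)$ adds one link in all possible ways and multiplies the coefficients of the two words it joins.

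A matching is an independent choice of links at each $v$. To make the coefficients independent too, we resolve them. Let $Q=\bigotimes_i\B_{\tau(i)}$. For a link $\lambda=(i,i')$ at $v$, take the bar resolution
\[B(\B_{v-1},\B_v,\B_v)\to\B_{v-1}\]
by free $\B_{v-1}\otimes\B_v$-modules. Let $P_\lambda$ be its base change to $Q$ along the factors $i$ and $i'$. This is a semifree differential graded $Q$-module in nonnegative degrees. The inclusion $Q\to P_\lambda$ of bar degree zero is an isomorphism in total degree zero. Put
\[N_v=\bigoplus_\mu\Sigma^{\nu_v-|\mu|}\bigotimes_{\lambda\in\mu}P_\lambda,\]
where $\mu$ runs over the matchings consisting of links at $v$, and the tensor product is over $Q$. The differential is the internal one plus the sum, over all ways to add a link $\lambda$, of the maps induced by $Q\to P_\lambda$. It squares to zero, since two links can be added in either order.

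Let $N$ be the tensor product of all the $N_v$ over $Q$. The augmentations of the bar resolutions define a chain map $N\to M(\tau)$. Filter both sides by the number of links. For a fixed matching, each word starting in type $v$ contributes to $N$ the derived tensor product
\[\B_v\otimes^{\mathbf L}_{\B_{v+1}}\B_{v+1}\otimes^{\mathbf L}_{\B_{v+2}}\B_{v+2}\otimes^{\mathbf L}\cdots\simeq\B_v,\]
which is its contribution to $M(\tau)$. So $N\to M(\tau)$ is a quasi-isomorphism.

Each $N_v$ is a semifree module over the nonnegatively graded algebra $Q$, so connectivities add under the tensor product. It remains to show that $H_iN_v=0$ for $i<c_v$. As $|\mu|\leq\min(\nu_{v-1},\nu_v)$, this is clear unless $\nu_v=\nu_{v-1}>0$. In that case the degree zero part of $N_v$ has one copy of $Q_0$ for each perfect matching $\mu$. Delete one link from $\mu$. The result has $\mu$ as its only extension, so the whole copy of $Q_0$ consists of boundaries. Hence $H_0N_v=0$.
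\end{proof}

\section{The structure of the Adams lines}\label{sec:lines}

By Pr.\ref{prop:connectivity}, only typings of small cost matter in low filtration. We show that these occupy few binary digits, and then deduce our algebraic results.

\subsection{Cuts}

Call an integer $u\geq0$ a \emph{cut} of $\tau$ if
\[\nu_u=0\qquad\text{and}\qquad\sum_{v<u}\nu_v2^v<2^u.\]
At a cut, the $u$th binary digit of $|\tau|$ is zero. Moreover, the letters of type less than $u$ have total weight equal to the residue of $|\tau|$ modulo $2^u$.

\begin{lemma}\label{lem:cuts}
Let $s\geq1$. If $c(\tau)\leq s$, then fewer than $3s$ nonnegative integers fail to be cuts of $\tau$.
\end{lemma}

\begin{proof}
We may assume there is at least one letter. The sequence $\nu_v$ begins and ends at zero, so its total ascent and total descent are the same number $\rho$, and $\rho\leq s$.

First consider the $v$ with $\nu_v>0$. At most $s$ of them have $\nu_v\geq\nu_{v-1}$, since each of these has $c_v\geq1$. At most $\rho-1$ have $\nu_v<\nu_{v-1}$, since at least one descent ends at zero.

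It remains to count the non-cuts with $\nu_u=0$. Consider the carry $\kappa_u=\lfloor2^{-u}\sum_{v<u}\nu_v2^v\rfloor$. It satisfies $\kappa_0=0$ and
\[\kappa_{u+1}=\lfloor(\kappa_u+\nu_u)/2\rfloor\leq\max(\kappa_u,\nu_u).\]
Across a maximal interval on which $\nu$ is positive, the carry rises by at most the maximum of $\nu$ on that interval. These maxima sum to at most $\rho$. Outside these intervals the carry never rises, and it falls at every non-cut. So there are at most $\rho$ such non-cuts, and at most $s+2\rho-1<3s$ non-cuts in all.
\end{proof}

\subsection{Proof of the structure theorem}

We use the following standard observation. If a map of finitely filtered complexes is an isomorphism on $E^2$-pages in total degrees at most $s+1$, then its cone has no homology in those degrees. Together with Lm.\ref{lem:criterion} applied to the cone, this shows that $\Delta$ or $V$ is an isomorphism on $H_s$ provided that, for every $r$ and some $l>s+2$, it is an isomorphism on the $E^2$-pages of Pr.\ref{prop:ss} in degrees at most $s+1$.

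\begin{proof}[Proof of Th.\ref{thm:structure}]
For part 1, Lm.\ref{lem:cuts} shows that a typing of cost at most $s$ has $\alpha(|\tau|)<3s$. So every typing of weight $t$ has cost greater than $s$. By Prs.\ref{prop:ss} and \ref{prop:connectivity}, $H_i\partial_{r,l}C_t=0$ for $i\leq s$, all $r$, and $l>s+1$. Now apply Lm.\ref{lem:criterion}.

For part 2, we may assume $a>0$, so that $j>d$. By Lm.\ref{lem:cuts}, every typing of cost at most $s+1$ has a cut $u$ with $j-d\leq u<j$.

Let $(\tau,I)$ be a pair as in Pr.\ref{prop:ss}. Call it \emph{separated} if there is a $u\geq j-d$ such that all letters of $I$ have type less than $u$ and all other letters have type greater than $u$. In that case no word can contain letters from both sides, so the coproduct gives an isomorphism
\[M(\tau)\simeq M(\tau|_I)\otimes M(\tau|_{I^c}).\]
Also, $I$ is then the only subset of weight $a$. Indeed, $a<2^u$, so any such subset is contained in $I$.

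It now suffices to show that only separated pairs contribute to either $E^2$-page in degrees at most $s+1$. If $\tau$ contributes to the source, then $c(\tau)\leq s+1$. Choose a cut $u$ as above. The letters of type less than $u$ have weight $a$, so they form a set $I$ with $(\tau,I)$ separated.

If $(\tau,I)$ contributes to the target, then $c(\tau|_{I^c})\leq s+1$. Choose a cut $u$ of $\tau|_{I^c}$ as above. Since $2^u$ divides $b$, all letters of $I^c$ have type greater than $u$. Since $a<2^u$, all letters of $I$ have type less than $u$. So the pair is separated.

For part 3, the rule $\tau\mapsto\tau-1$ is a cost-preserving bijection from the typings of weight $2t$ with no letter of type $0$ to the typings of weight $t$. Let $\tau$ have weight $2t$ and cost at most $s+1$. Among the $3s+3$ integers from $s+2$ to $d$ there is a cut $u$. Since $2^u$ divides $2t$, every letter has type greater than $u$, hence at least $s+3$. By Lm.\ref{lem:divided}, the map $M(\tau)\to M(\tau-1)$ is an isomorphism in degrees at most $s+2$. It is therefore an isomorphism on homology in degrees at most $s+1$. Typings of larger cost contribute to neither side in these degrees.
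\end{proof}

\begin{proof}[Proof of Th.\ref{thm:finite}]
Let $t>0$ and $d=4s+4$. We apply the three parts of Th.\ref{thm:structure} in turn. If $\alpha(t)\geq3s$, then $\Ext^{s,t}=0$. If the binary expansion of $t$ has $d$ consecutive zeros between two ones, then $\Ext^{s,t}$ consists of decomposables, because $\Ext^{0,a}=0$ for $a>0$. If $2^{d+1}$ divides $t$, then $\Ext^{s,t}=\Sq^0\Ext^{s,t/2}$.

In every other case $t$ has fewer than $3s$ ones, each followed by at most $d$ zeros. So $t<2^{3s(d+1)}$. Since $\Sq^0$ preserves decomposables, induction on $t$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Cor.\ref{cor:bounded}]
Consider $\bigoplus_{i\leq s}\Ext^{i,t}$. We may assume $\alpha(t)<3s$. Break the binary expansion of $t$ at each run of at least $d$ zeros. This writes $t$ as a sum of fewer than $3s$ numbers, each a power of $2$ times a number bounded in terms of $s$. By part 3 of Th.\ref{thm:structure}, the Ext groups of each summand in filtrations at most $s$ have bounded dimension. By part 2, so do those of $t$. The claim about $\pi_k\Sph$ follows from the ASS.

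Finally, $(\Sq^0)^d$ takes values in degrees divisible by $2^d$, where $\Sq^0$ is injective.
\end{proof}

\section{Spectra in highly divisible degrees}\label{sec:spectra}

We now lift part 2 of Th.\ref{thm:structure} to homotopy theory. The objects we construct have cells in nonpositive dimensions only, which makes it easy to map out of them.

\subsection{Diagonal towers}

A \emph{tower} is a sequence of spectra $\cdots\to F^1X\to F^0X=X$. We write $X/F^s$ for the cofibre of $F^sX\to X$, and we tensor towers by Day convolution. A tower has a spectral sequence in homology, in which $d_r$ raises the filtration by $r$ and lowers the degree by $1$.

\begin{mydef}
A tower $X$ is \emph{diagonal} if, for each $j$, the filtration $j$ part of the $E_2$-page of its homology spectral sequence is concentrated in degree $-j$. We then call this part $\E^j(X)$. For a spectrum $Z$, we put
\[[X,Z]_c=\colim_s\,[X/F^s,Z],\qquad H^i_c(X)=[X,\Sigma^iH]_c.\]
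\end{mydef}

\begin{lemma}\label{lem:diagonal}
Let $X$ be diagonal.
\begin{enumerate}
\item We have $H_c^{-j}(X)=\E^j(X)^\vee$, and $H^i_c(X)=0$ for $i>0$. Every class in $H_c^{-j}(X)$ is represented on $X/F^{j+1}$. A cohomology class on $X/F^s$ which vanishes in $H^\ast_c(X)$ already vanishes on $X/F^{s+1}$.
\item If $X'$ is diagonal, then so is $X\otimes X'$, and $\E^\ast(X\otimes X')=\E^\ast(X)\otimes\E^\ast(X')$.
\item A map of diagonal towers which is an isomorphism on $\E^\ast$ induces an isomorphism on $[-,Z]_c$ whenever $\pi_\ast Z$ is a finite $2$-group.
\end{enumerate}
\end{lemma}

\begin{proof}
The differentials $d_r$ with $r\geq2$ vanish for degree reasons. So the associated graded of $H_\ast(X/F^s)$ consists of $\E^j$ in filtration $j<s-1$, and of the cokernel of $d_1$ in filtration $s-1$. This cokernel contains $\E^{s-1}$. It follows that for every $s'>s$, the image of $H_\ast(X/F^{s'})\to H_\ast(X/F^s)$ is $\bigoplus_{j<s}\E^j$. Dualising gives part 1.

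Part 2 is the K\"unneth theorem. Part 3 follows from part 1 and the five lemma, since $Z$ is built from finitely many shifts of $H$.
\end{proof}

\subsection{Construction of the towers}

Fix a nonprincipal ultrafilter $\U$ on the positive integers. For spectra $X_n$, put
\[\prod_\U X_n=\colim_{U\in\U}\prod_{n\in U}X_n.\]
This functor is exact and lax monoidal, and it commutes with tensoring by a finite spectrum. Its homotopy groups are the ultraproducts of the groups $\pi_\ast X_n$.

\begin{mydef}
Let $t=(t_n)$ be a sequence of positive integers whose $2$-adic valuations tend to infinity. Let $F^\bullet\Sph$ be the Adams tower of the sphere. Define the tower $\Pi(t)$ by
\[F^s\Pi(t)=\prod_\U\Sigma^{-t_n}F^s\Sph.\]
\end{mydef}

The homotopy spectral sequence of $\Pi(t)$ is the ultraproduct of shifted copies of the ASS. Its homology spectral sequence is much smaller.

\begin{prop}\label{prop:cells}
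The tower $\Pi(t)$ is diagonal, and the Hurewicz map identifies $\E^j(\Pi(t))$ with the finite-dimensional vector space $\prod_\U\Ext^{j,t_n}$.
\end{prop}

\begin{proof}
Write $\Ext(W)$ for the Adams $E_2$-page of a spectrum $W$. Fix a finite $W$ and integers $j$ and $w$. We claim that for all large $n$, multiplication is an isomorphism
\[\bigoplus_{i+i'=j}\Ext^{i,w}(W)\otimes\Ext^{i',t_n}\to\Ext^{j,w+t_n}(W).\]
For $W=\Sph$ and $w\geq0$, this is part 2 of Th.\ref{thm:structure}. For $W=\Sph$ and $w<0$, the left side is zero. The right side is zero by part 1, because $\alpha(t_n+w)$ tends to infinity. The general case follows from the five lemma, by filtering $H_\ast W$ by degree.

Now write $H$ as the colimit of its finite skeleta $W$. In filtration $j$ and degree $w-j$, the homology $E_2$-page of $\Pi(t)$ is
\[\colim_W\prod_\U\Ext^{j,w+t_n}(W)\simeq\bigoplus_{i+i'=j}\Big(\colim_W\Ext^{i,w}(W)\Big)\otimes\prod_\U\Ext^{i',t_n}.\]
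The colimit on the right is $\Ext^{i,w}(H)$. This is $\F$ for $i=w=0$ and zero otherwise. The finiteness of the dimension is Cor.\ref{cor:bounded}.
\end{proof}

\begin{prop}\label{prop:kunneth}
For each $n$, let $j_{1,n}<\cdots<j_{m,n}$ be positive integers. Suppose that $j_{1,n}$ and all the differences $j_{k+1,n}-j_{k,n}$ tend to infinity with $n$. Put $\Pi_k=\Pi\big((2^{j_{k,n}})_n\big)$ and $\Pi=\Pi\big((\sum_k2^{j_{k,n}})_n\big)$. Then multiplication
\[\Pi_1\otimes\cdots\otimes\Pi_m\to\Pi\]
induces an isomorphism on $[-,Z]_c$ whenever $\pi_\ast Z$ is a finite $2$-group.
\end{prop}

\begin{proof}
Both towers are diagonal. By Pr.\ref{prop:cells}, the induced map on $\E^\ast$ is given by multiplication in Ext. Ultraproducts commute with tensor products of vector spaces of bounded dimension. So this map is an isomorphism, by repeated use of part 2 of Th.\ref{thm:structure}. Now apply Lm.\ref{lem:diagonal}.
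\end{proof}

\section{Detection results for products}\label{sec:detection}

By Pr.\ref{prop:kunneth}, we can detect a product by detecting its factors separately. We begin with a single factor.

\subsection{Detecting $\eta_j$ on a Moore spectrum}

Let $j_n$ tend to infinity, with $j_n\geq4$, and let $\Pi=\Pi\big((2^{j_n})_n\big)$. A choice of elements $\eta_{j_n}$ defines a class $\eta_\infty\in\pi_0\Pi$. Put $P=\Sigma^{-2}\Sph/2$, so that $\widetilde v_1\in\pi_0P$.

\begin{prop}\label{prop:moore}
For every $N\geq0$, there is a class $\rho\in[\Pi,\tau_{\leq N}P]_c$ which sends $\eta_\infty$ to $\pm\widetilde v_1$.
\end{prop}

\begin{proof}
By Pr.\ref{prop:cells}, $\E^0=0$, the space $\E^1$ is spanned by $h=(h_{j_n})$, and $\E^2$ contains the nonzero class $b=(h_{j_n-1}^2)$. Let $h^\ast$ generate $H_c^{-1}(\Pi)$, and choose $b^\ast\in H_c^{-2}(\Pi)$ with $b^\ast(b)=1$.

We first show that $\Sq^1b^\ast=h^\ast$. Otherwise $\Sq^1b^\ast=0$. Represent $b^\ast$ on $\Pi/F^3$. By Lm.\ref{lem:diagonal}, its Bockstein vanishes on $\Pi/F^4$, so there it lifts to $\Z/4$-coefficients. The class $b$ detects an element $z\in\pi_{-2}(\Pi/F^4)$, because any differential on $b$ lands in filtration at least $4$. The lift of $b^\ast$ sends $z$ to a generator of $\Z/4$. However, $2z$ lies in the last filtration, where it is represented by $h_0b=d_2(h)$. So $2z=0$, a contradiction.

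Next, regard $b^\ast$ as a map to $\tau_{\leq-2}P=\Sigma^{-2}H$. The obstructions to lifting it up the Postnikov tower of $P$ lie in groups built from $H_c^i(\Pi)$ with $i\geq0$. These vanish, so $b^\ast$ lifts to a class $\rho\in[\Pi,\tau_{\leq N}P]_c$.

It remains to show that $\rho(\eta_\infty)$ projects to $\eta$ on the top cell. Let $Y$ be the fibre of $\Sq^2\colon H\to\Sigma^2H$. There is a map $\Sph\to Y$ which is nonzero on $\pi_0$ and $\pi_1$. Composing $\rho$ with the projection to the top cell and with this map gives a class
\[\rho'\in[\Pi,\Sigma^{-1}Y]_c.\]
It lifts $\Sq^1b^\ast=h^\ast$, and it is the only such lift because $H^0_c(\Pi)=0$.

We may therefore compute $\rho'(\eta_\infty)$ from any lift. Represent $h^\ast$ on $\Pi/F^2$. By Lm.\ref{lem:diagonal}, the class $\Sq^2h^\ast$ vanishes on $\Pi/F^3$, so $\rho'$ is represented there. The class $h$ detects an element $y\in\pi_{-1}(\Pi/F^3)$, and $\rho'(y)$ is nonzero. In $\pi_0(\Pi/F^3)$, both $\eta y$ and $\eta_\infty$ lie in the last filtration and are represented by $h_1h$. Hence they are equal, and
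\[\rho'(\eta_\infty)=\eta\,\rho'(y)\neq0.\qedhere\]
\end{proof}

\subsection{Products of arbitrary length}

We prove a slightly more general form of Th.\ref{thm:products}.

\begin{theorem}\label{thm:general}
Let $m\geq1$ and $x\in\pi_q\Sph$. Suppose that $x\cdot\widetilde v_1^{\,\otimes m}$ is nonzero in $\pi_\ast\big((\Sph/2)^{\otimes m}\big)$. Then there are integers $e$ and $s$ such that
\[x\,\eta_{j_1}\cdots\eta_{j_m}\]
is nonzero, and of Adams filtration less than $s$, whenever $j_1\geq e$ and all $j_{k+1}-j_k\geq e$.
\end{theorem}

\begin{proof}
Suppose not. Then for each $n$ we can choose indices $j_{k,n}$, with $j_{1,n}\geq n+3$ and all gaps at least $n$, and elements $\eta_{j_{k,n}}$ whose product with $x$ lifts to $F^n\Sph$.

Form the towers $\Pi_k$ and $\Pi$ of Pr.\ref{prop:kunneth}, and let $\eta_{\infty,k}\in\pi_0\Pi_k$ be the resulting classes. Put
\[X=\Pi_1\otimes\cdots\otimes\Pi_m,\qquad \omega=x\cdot\eta_{\infty,1}\otimes\cdots\otimes\eta_{\infty,m}\in\pi_qX.\]
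By our choices, $\omega$ maps to zero in $\pi_q(\Pi/F^s)$ for every $s$.

Let $N=q+2m$ and $Z=\tau_{\leq q}(P^{\otimes m})$, so that $\pi_\ast Z$ is a finite $2$-group. Since $P$ is $(-2)$-connective, $Z$ is also the $q$-truncation of $(\tau_{\leq N}P)^{\otimes m}$. By Pr.\ref{prop:moore}, for some $s$ there are maps $\rho_k\colon\Pi_k/F^s\to\tau_{\leq N}P$ sending $\eta_{\infty,k}$ to $\pm\widetilde v_1$. The tower $\bigotimes_k\Pi_k/F^s$ vanishes in filtrations at least $ms$, so we obtain a composite
\[X/F^{ms}\to\bigotimes_k\Pi_k/F^s\xrightarrow{\ \otimes\rho_k\ }(\tau_{\leq N}P)^{\otimes m}\to Z.\]
It sends $\omega$ to $\pm x\cdot\widetilde v_1^{\,\otimes m}$, which is nonzero.

By Pr.\ref{prop:kunneth}, this class in $[X,Z]_c$ comes from $[\Pi,Z]_c$. So $\omega$ has nonzero image in $\pi_q(\Pi/F^{s'})$ for some $s'$, a contradiction.
\end{proof}

\begin{proof}[Proof of Th.\ref{thm:products}]
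The class $\widetilde v_1$ is nonzero in the homology of $\Sph/2$ with respect to the first Morava $K$-theory. By the K\"unneth theorem for that theory, every $\widetilde v_1^{\,\otimes m}$ is nonzero. Apply Th.\ref{thm:general} with $x=1$.
\end{proof}

\begin{remark}
The products in Th.\ref{thm:products} lie in distinct stems. So for every $m$ there are an $s$ and a constant $c>0$ such that, for all large $T$, at least $c(\log T)^m$ stems below $T$ contain a nonzero element of Adams filtration less than $s$. Conversely, part 1 of Th.\ref{thm:structure} shows that for fixed $s$ the number of such stems is $O\big((\log T)^{3s}\big)$.
\end{remark}

\end{document}
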